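\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\fl}{\mathbf{f}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Var}{Var}

\title{Subdiffusivity of the critical Vertex Reinforced Jump Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Vertex Reinforced Jump Process on $\Z^d$, $d\geq3$, at the critical weight $W_c$ separating recurrence from transience. We prove that it is subdiffusive by a power: its displacement at time $t$ is at most of order $t^{1/(2+\kappa)}$ for some $\kappa>0$. This follows from a power-law upper bound on the conductivity of the critical $\mathrm{H}^{2|2}$ supersymmetric hyperbolic sigma model, which also shows that the conductivity vanishes at least like a power of $W-W_c$ as $W\downarrow W_c$. The proof combines a potential theory for reinforced excursions with an estimate on their sumsets.
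\end{abstract}

\maketitle

\section{Introduction}
The scaling theory of localization~\cite{Weg76,AALR79} predicts that transport at the Anderson transition is anomalous. At the critical point, the conductivity of a sample of size $L$ should decay like $L^{2-d}$, and a particle should travel a distance $t^{1/d}$ in time $t$; see~\cite{OK97} for numerical evidence. Zirnbauer~\cite{Zir91} introduced the $\mathrm{H}^{2|2}$-model as a simplified field theory for this transition. On $\Z^d$ with $d\geq3$, it has a localized and a delocalized phase~\cite{DS10,DSZ10}.

The particle associated with the $\mathrm{H}^{2|2}$-model is the Vertex Reinforced Jump Process (VRJP)~\cite{DV02}. This is the process $(Y_t)_{t\geq0}$, started at $0$, which jumps to a neighbor $y$ of its current position at rate
\[
W\Big(1+\int_0^t\mathbf 1_{\{Y_s=y\}}\,ds\Big).
\]
Sabot and Tarr\`es~\cite{ST15} showed that, up to a time change, it is a random walk in an environment given by the $\mathrm{H}^{2|2}$ field. The isomorphism theorem of~\cite{BHS19} identifies the two-point function of the field with the Laplace transform in time of the law of $Y_t$. Chang, Huang, Liu and Zeng~\cite{CHLZ25} derived such isomorphisms from a Bayes formula. They also built a reinforced loop soup out of one VRJP trajectory started at a root vertex, with the aim of studying the model non-perturbatively through its random paths.

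Here we use the excursions from the root to study the critical point. By Poudevigne's monotonicity theorem~\cite{Pou24}, there is $W_c\in(0,\infty)$ such that the VRJP on $\Z^d$, $d\geq3$, is recurrent for $W<W_c$ and transient for $W>W_c$. Diffusive behavior is known for large $W$~\cite{SZ19}. The paper~\cite{BLPS25} obtains moment bounds above the slab threshold for $d\geq4$ and lists conjectures on the transition. The transition on regular trees is analyzed in~\cite{PW23}. We know of no earlier bound on the displacement exponent at $W_c$ on $\Z^d$ that is better than the diffusive value $1/2$.

\subsection{Main results}
Write $|x|$ for the sup norm and $\Lambda_L=\{x\in\Z^d:|x|\leq L\}$.

\begin{theo}[Critical subdiffusivity]\label{th:walk}
Let $d\geq3$. There are $\kappa>0$ and $C<\infty$, depending only on $d$, such that for all $0<W\leq W_c$, $L\geq1$ and $t>0$,
\[
\P\Big[\max_{s\leq t}|Y_s|\geq L\Big]\leq\frac{Ct}{L^{2+\kappa}}.
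\]
In particular, $\E[\max_{s\leq t}|Y_s|^2]\leq Ct^{2/(2+\kappa)}$.
\end{theo}

This is an analog, in every dimension where the transition exists, of Kesten's theorem for the random walk on the planar incipient infinite cluster~\cite{Kes86}. We deduce it from a statement about the field. Consider the horospherical coordinate $u$ of the $\mathrm{H}^{2|2}$-model on $\Lambda_{2L}\setminus\Lambda_L$, pinned to zero outside this annulus. Let $N_W(L)$ be the expected effective conductance across the annulus, for the conductances $We^{u_x+u_y}$. The conductivity at scale $L$ is $L^{2-d}N_W(L)$.

\begin{theo}[Power-law decay of the critical conductivity]\label{th:cond}
With $\kappa$ and $C$ as above, $L^{2-d}N_W(L)\leq CL^{-\kappa}$ for all $0<W\leq W_c$ and $L\geq1$.
\end{theo}

Our exponent $\kappa$ is small. We do not reach the predicted value $\kappa=d-2$, and we prove no lower bound on the displacement.

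The proof shows that a conductivity larger than $L^{-\kappa}$ at one large scale forces transience. It has three parts.
\begin{enumerate}
\item \emph{An annealed capacity.} The expected conductance between two sets behaves like a capacity. It satisfies a quantitative Rayleigh principle, a concentration bound and a gluing inequality.
\item \emph{Crossing excursions are wide.} An annulus could be a good conductor because it contains many thin, disjoint wires. We rule this out. The current in thin wires would be very sensitive to $W$, whereas their probability is not. It follows that the sumset of a crossing excursion with a line of current is much larger than a surface, so that excursions can be glued across scales.
\item \emph{A finite-size criterion.} If a box has polynomially large capacity relative to a polynomially larger box, then the VRJP is transient.
\end{enumerate}

Several ideas come from earlier work. The two-vertex change of variables in Lemma~\ref{lem:rayleigh}, and the comparison with deterministic networks, go back to~\cite{Pou24}. The Bayesian use of the environment is in the spirit of~\cite{STZ17,CHLZ25}. Bounding the sensitivity to a parameter by the square root of a volume is the principle behind~\cite{CCFS86,AKN87}. Section~\ref{sec:criterion} adapts a reflection argument used by Cerf~\cite{Cer15} and the idea of sprinkling an everywhere percolating graph~\cite{BT17}.

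\subsection{Structure of the paper}
Section~\ref{sec:back} recalls the results that we use. Sections~\ref{sec:cap}, \ref{sec:wide} and~\ref{sec:criterion} treat the three parts above. The main theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:cons} gives two consequences.

\section{Backgrounds}\label{sec:back}
Standard facts on electrical networks can be found in~\cite{LP16}.

\subsection{The random potential}
Consider a connected, locally finite graph with positive edge weights $W_{xy}$. Its vertices are split into a finite set $V$ and a nonempty set $\partial$ of \emph{wired} vertices, which together play the role of a root. Put $\eta_x=\sum_{y\in\partial}W_{xy}$. For $\beta\in\mathbb R^V$, define $H=\operatorname{diag}(\beta)-W$ on $V$ and $G=H^{-1}$. Let $\P$ be the law with density
\begin{equation}\label{eq:density}
\frac{\mathbf 1_{\{H>0\}}}{\sqrt{(2\pi)^{|V|}\det H}}\exp\Big(-\tfrac12\langle1,H1\rangle-\tfrac12\langle\eta,G\eta\rangle+\langle\eta,1\rangle\Big).
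\end{equation}
Set $\psi=G\eta$ on $V$ and $\psi=1$ on $\partial$. Then $u=\log\psi$ is the horospherical field of the $\mathrm{H}^{2|2}$-model pinned on $\partial$, and $\beta_x\psi_x=\sum_yW_{xy}\psi_y$ for $x\in V$.

The \emph{weight} of a path $\omega=(x_0,\dots,x_n)$ whose interior vertices lie in $V$ is
\[
\wt(\omega)=\prod_{i=1}^nW_{x_{i-1}x_i}\prod_{i=1}^{n-1}\beta_{x_i}^{-1}.
\]
For $x\neq y$, the number $\beta_x\beta_yG(x,y)$ is the total weight of the paths from $x$ to $y$ in $V$.

\begin{theoA}[{\cite{STZ17}, \cite[Theorem~1, Lemmas~4 and~5]{SZ19}}]\label{th:beta}
Formula~\eqref{eq:density} is a probability density, and the following hold.
\begin{enumerate}
\item For $\lambda\in(-1,\infty)^V$, with $\theta=\sqrt{1+\lambda}$ on $V$ and $\theta=1$ on $\partial$,
\begin{equation}\label{eq:laplace}
\E\big[e^{-\frac12\langle\lambda,\beta\rangle}\big]=\prod_{\{x,y\}}e^{-W_{xy}(\theta_x\theta_y-1)}\prod_{x\in V}\theta_x^{-1}.
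\end{equation}
\item Given $\beta$ on $U\subset V$, the Schur complement of $H$ on $V\setminus U$ has the law~\eqref{eq:density} for the weights $\widehat W_{xy}$, $x\neq y$. Here $\widehat W_{xy}$ is the total weight of the paths from $x$ to $y$ with interior in $U$.
\item $\E[\psi_x]=1$, and $\Var\langle a,\psi\rangle=\E\langle a,Ga\rangle$ for $a\in\mathbb R^V$.
\end{enumerate}
\end{theoA}

We use four standard consequences.
\begin{itemize}
\item \emph{Restriction.} The law of $\beta$ on a set depends only on the weights of the edges touching it. It does not change when other vertices are wired.
\item \emph{Independence.} The restrictions of $\beta$ to sets at graph distance at least $2$ are independent.
\item \emph{Tilting.} Under the law proportional to $e^{-\frac12\langle\lambda,\beta\rangle}\P$, the field $\theta^2\beta$ has the law~\eqref{eq:density} for the weights $W^\theta_{xy}=\theta_x\theta_yW_{xy}$. Rescaling $(W,\beta)$ in this way multiplies $\wt(\omega)$ by $\theta_{x_0}\theta_{x_n}$.
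\item \emph{One vertex.} Let $w_x$ be the total weight of the paths from $x$ to $\partial$ with interior in $V\setminus\{x\}$. Then $\psi_x=w_xG(x,x)$. Given $\beta$ off $x$, the variable $G(x,x)$ is distributed as the hitting time of $1$ by a Brownian motion with drift $w_x$. Thus $\psi_x$ is inverse Gaussian with mean $1$ and variance $1/w_x$, and $\P[G(x,x)>t]\leq t^{-1/2}$.
\end{itemize}

\subsection{The Vertex Reinforced Jump Process}
Given $\beta$, let $P_x$ be the law of the Markov process started at $x$, stopped on $\partial$, which jumps from $y$ to $z$ at rate $W_{yz}\psi_z/\psi_y$. Its jump chain is the random walk with conductances $c_{yz}=W_{yz}\psi_y\psi_z$.

\begin{theoA}[{\cite[Theorem~2]{ST15}, \cite[Theorem~1, Proposition~3]{SZ19}}]\label{th:vrjp}
Up to a time change, the VRJP started at $x$ and stopped on $\partial$ has law $\E[\psi_xP_x[\,\cdot\,]]$. On $\Z^d$ with constant weights, the VRJP is either almost surely recurrent or almost surely transient. It is recurrent if and only if $\psi_0$, computed with $V=\Lambda_n$, tends to $0$ almost surely as $n\to\infty$.
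\end{theoA}

The factor $\psi_x$ comes from moving the starting point of the mixing measure from the root to $x$, as in~\cite{CHLZ25}.

\subsection{Sumsets}
For $\Gamma\subset\Z^d$, let $n\Gamma$ be the $n$-fold sumset $\Gamma+\dots+\Gamma$.

\begin{theoA}[{Pl\"unnecke's inequality, see~\cite[Section~6.5]{TV06}}]\label{th:plun}
If $R,\Gamma\subset\Z^d$ are finite and nonempty and $|R+\Gamma|\leq k|R|$, then $|n\Gamma|\leq k^n|R|$ for all $n\geq1$.
\end{theoA}

\subsection{Conventions}
On $\Z^d$ we take $d\geq3$ and a constant weight $W$ in a fixed compact neighborhood of $W_c$ in $(0,\infty)$. The constants $c,C$, and the meaning of ``large'', are uniform in such $W$. For $R\subset\Z^d$, the set $R^+$ consists of $R$ and its neighbors. By~\eqref{eq:laplace}, $\beta_x$ has an exponential tail. If $S$ is finite and $|s|\leq1/2$, then~\eqref{eq:laplace} also gives
\begin{equation}\label{eq:subgauss}
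0\leq\log\E[e^{-sT_S}]+s\E[T_S]\leq Cs^2|S|,\qquad\text{where }T_S=\tfrac12\sum_{x\in S}\beta_x.
\end{equation}
If a path $\omega$ has range $R$ and $S\supset R^+$, then tilting and restriction give
\begin{equation}\label{eq:changeW}
\E_{(1+s)W}[\wt(\omega)]=(1+s)\,\frac{\E_W[\wt(\omega)e^{-sT_S}]}{\E_W[e^{-sT_S}]}.
\end{equation}

\section{An annealed capacity}\label{sec:cap}

\subsection{Excursions}
An \emph{excursion} is a path from $\partial$ to $\partial$ with interior in $V$. Let $\bn$ be the random measure that gives mass $\wt(\omega)$ to each excursion. It is the usual excursion measure of the network $(c_{xy})$, and it is invariant under time reversal. For $S\subset V$,
\[
m(S)=\bn[\text{hit }S]
\]
is the effective conductance between $S$ and $\partial$. The excursions that begin with a given path $\omega$ ending at $y$ have mass $\wt(\omega)\psi_y$. If $\omega$ visits $y$ only once, the one-vertex property yields
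\begin{equation}\label{eq:prefix}
\E\,\bn[\text{begin with }\omega]=\E[\wt(\omega)].
\end{equation}

Let $A$ be finite, let $B$ have finite complement, and let them be disjoint. Write $w(A,B)$ for the total weight of the paths from $A$ to $B$ with interior outside $A\cup B$, and define
\[
\cp(A,B)=\E[w(A,B)].
\]
When $\partial=A\cup B$, the variable $w(A,B)=\bn[A\to B]$ is the effective conductance between $A$ and $B$. Hence $N_W(L)=\cp(\Lambda_L,\Lambda_{2L}^c)$. In this setting we write
\[
\Phi_x=P_x[\text{hit $A$ before $B$}],\qquad j_{xy}=c_{xy}(\Phi_x-\Phi_y).
\]
The current $j$ has strength and energy both equal to $w(A,B)$.

By~\eqref{eq:prefix} and restriction, whenever $B\subset\partial$,
\begin{equation}\label{eq:hit}
\E\,\bn[\text{start in $B$, hit $A$}]\leq\cp(A,B),\quad\text{with equality if }\partial\subset A\cup B.
\end{equation}
The same holds with $A$ and $B$ exchanged. Therefore $\cp$ is increasing in both sets and subadditive in $A$.

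\begin{lemm}[Ohm's bound]\label{lem:ohm}
Let $\partial=A\cup B$ and $U\subset V$, and let $\widehat W$ be as in Theorem~\ref{th:beta}. If $f$ is a deterministic function with $f=1$ on $A$ and $f=0$ on $B$, then
\[
\cp(A,B)\leq\sum_{\{x,y\}\subset U^c}\E[\widehat W_{xy}](f_x-f_y)^2.
\]
\end{lemm}
\begin{proof}
Reveal $\beta$ on $U$, and then at the other vertices one at a time. Revealing $z$ adds $\widehat W_{xz}\widehat W_{zy}/\widehat\beta_z$ to $\widehat W_{xy}$, where $1/\widehat\beta_z$ has conditional mean $1/\sum_y\widehat W_{zy}$. In the mean this is the star-mesh transformation, which preserves effective conductances. Effective conductance is concave in the weights. So the conductance between $A$ and $B$ in the network $\widehat W$ is a supermartingale, and its final value is $w(A,B)$. Bound its initial value by Dirichlet's principle.
\end{proof}

On $\Z^d$, taking $U=\emptyset$ gives, for each fixed $K\geq2$,
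\begin{equation}\label{eq:ohm}
\cp(A,B)\leq CL^{d-2}\qquad\text{if $A\subset\Lambda_{KL}$ and $\operatorname{dist}(A,B)\geq L$.}
\end{equation}
We also obtain, for $4K\ell\leq L$,
\begin{equation}\label{eq:scales}
L^{2-d}N_W(L)\leq C\ell^{2-d}\cp(\Lambda_\ell,\Lambda_{K\ell}^c).
\end{equation}
To see this, let $U$ be the annulus minus the spheres $\{|x|=L+2K\ell i\}$, and let $f$ decrease by at most $C\ell/L$ from one sphere to the next. Each sphere is covered by $C(L/\ell)^{d-1}$ translates of $\Lambda_\ell$. By subadditivity, the capacity between consecutive spheres is at most $C(L/\ell)^{d-1}\cp(\Lambda_\ell,\Lambda_{K\ell}^c)$, and~\eqref{eq:scales} follows.

\subsection{A quantitative Rayleigh principle}
The capacity is a smooth function of the positive weights, as one sees by writing~\eqref{eq:density} in the variables $u$.

\begin{lemm}\label{lem:rayleigh}
Let $\partial=A\cup B$. Then $\cp(A,B)$ is nondecreasing in each weight. If $x,y\in V$ are neighbors, then
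\[
\frac{\partial\cp(A,B)}{\partial W_{xy}}\geq c\,\E\Big[\frac{j_{xy}^2}{m(\{x\})}\Big],
\]
where $c>0$ is uniform for $W_{xy}$ in compact subsets of $(0,\infty)$.
\end{lemm}
\begin{proof}
For an edge between $A$ and $B$, monotonicity is clear. For an edge from $x\in V$ to $\partial$, condition on $\beta$ off $x$, whose law does not involve this edge. Then
\begin{equation}\label{eq:onesite}
w(A,B)=w'+ab\,G(x,x),\qquad\psi_x=(a+b)G(x,x),
\end{equation}
where $w',a,b$ are the effective weights between $A$ and $B$, $x$ and $A$, and $x$ and $B$. The conditional mean $w'+ab/(a+b)$ increases with $a$ and $b$.

Now label $x,y\in V$ as $1,2$ and condition on $\beta$ off $\{1,2\}$, whose law does not involve $W_{12}$. All expectations below are conditional. We are left with a two-vertex model. Its coupling $J$ is $W_{12}$ plus a nonnegative term that does not depend on $W_{12}$. Let $\eta=(\eta_1,\eta_2)$ now denote its boundary weights, and put $q=\eta_1+\eta_2$ and $p=\eta_1\eta_2$. Write the part of $\eta$ that comes from $A$ as $a=\lambda\eta+(s,-s)$. Since $w(A,B)=w'+\langle a,G(\eta-a)\rangle$, Theorem~\ref{th:beta}(3) gives
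\begin{equation}\label{eq:twosite}
\E[w(A,B)]=w'+\lambda(1-\lambda)q-s^2\E[(\psi_1-\psi_2)^2].
\end{equation}

Introduce
\[
M=\langle\eta,\psi\rangle,\quad\tau=\log\frac{\psi_1}{\psi_2},\quad z=2\sinh\frac\tau2,\quad g(\tau)=\eta_1e^{\tau/2}+\eta_2e^{-\tau/2},\quad I=J+\frac pM.
\]
Then $\psi_1\psi_2=M^2/g^2$, $\det H=Ig^2/M$, $\langle1,H1\rangle=Iz^2+q^2/M$ and $d\beta=\det H\,du$. So $(M,\tau)$ has density
\[
\frac1{2\pi}M^{-3/2}e^{-(M-q)^2/2M}\,\sqrt I\,e^{-Iz^2/2}g(\tau).
\]
The even part of $g(\tau)\,d\tau$ is $q\,dz$. Hence $M$ is inverse Gaussian with mean and variance $q$, whatever $J$ is. Given $M$, the variable $z^2$ has the law of $\zeta^2/I$ with $\zeta$ standard normal. Using $g(\tau)g(-\tau)=q^2+pz^2$ and symmetrizing again, we get
\[
\E[(\psi_1-\psi_2)^2]=\E\Big[\frac{M^2\zeta^2}{q^2I+p\zeta^2}\Big].
\]
Since $p\leq q^2$ and $I\geq W_{12}$, the derivative of~\eqref{eq:twosite} in $J$ is at least $cs^2q^{-2}\E[M^2I^{-2}]$.

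On the other hand, $|j_{12}|=W_{12}|s|q/\det H$ and $qe^{-|\tau|/2}\leq g\leq qe^{|\tau|/2}$. Thomson's principle in the two-vertex network gives $1/m(\{1\})\leq1/M+1/(J\psi_1\psi_2)$. Together with $e^{|\tau|}\leq2+z^2$, these imply
\[
\E[j_{12}^2/m(\{1\})]\leq Cs^2q^{-2}\,\E[(M+q^2)I^{-2}].
\]
Finally, $I^{-2}$ is an increasing function of $M$. Apply Chebyshev's association inequality to the law of $M$ and to its size-biased law. This shows that $\E[M^2I^{-2}]$ is at least $q^2\E[I^{-2}]$ and at least $\E[MI^{-2}]$.
\end{proof}

\subsection{Concentration and gluing}
The next two lemmas rest on one observation: conditioning on trajectories increases the weights, and hence all capacities.

\begin{lemm}[Concentration]\label{lem:gamma}
Let $S\subset V$, $w=w(S,\partial)$ and $\lambda\geq1$. Given $\beta$, let $\mathcal C_\lambda$ be a Poisson process of excursions through $V$ with intensity $\frac12(\lambda^2-1)\bn$. Then
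\[
\P[\mathcal C_\lambda\text{ avoids }S]=\E[e^{-(\lambda-1)w}]\leq\lambda^{-\E[w]}.
\]
In particular, $\Var w\leq\E[w]$.
\end{lemm}
\begin{proof}
Given $\beta$ off $S$, the model on $S$ has boundary weights $\widehat\eta$ of total mass $w$, and $m(S)=\langle\widehat\eta,G\widehat\eta\rangle$. Since~\eqref{eq:density} also integrates to one for $\lambda\widehat\eta$, the conditional probability of avoiding $S$ is $e^{-(\lambda-1)w}$.

The likelihood of a configuration $(\omega_i)$ is proportional to $e^{-\frac12(\lambda^2-1)\langle\eta,G\eta\rangle}\prod_i\wt(\omega_i)$. The first factor changes $\eta$ into $\lambda\eta$. The second is a mixture of exponentials in the values of $\beta$ at the visited vertices. So, given $\mathcal C_\lambda$, the law of $\beta$ is a mixture of laws under which
\begin{equation}\label{eq:posterior}
\theta^2\beta\text{ has weights }W^\theta,\quad\text{with $\theta\geq1$, $\theta=\lambda$ on $\partial$, and $\theta=1$ at unvisited vertices of $V$.}
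\end{equation}
If $S$ is avoided, this rescaling multiplies $w$ by $\lambda$, and Lemma~\ref{lem:rayleigh} gives $\E[w\mid\mathcal C_\lambda]\geq\E[w]/\lambda$. Thus $p(\lambda)=\E[e^{-(\lambda-1)w}]$ satisfies
\[
-p'(\lambda)=\E[w;\,\mathcal C_\lambda\text{ avoids }S]\geq p(\lambda)\E[w]/\lambda.
\]
Integrating proves the inequality. Expanding it to second order at $\lambda=1$ bounds the variance.
\end{proof}

We set $\cp(R,B)=\infty$ when $R$ meets $B$.

\begin{lemm}[Gluing]\label{lem:glue}
On $\Z^d$, let $\partial=F\cup B$ with $F$ finite, and let $k\geq C\log(2+|F|)$. Suppose that the excursions from $F$ whose range $R$ satisfies $\cp(R,B)\geq k$ have $\E\bn$-mass at least $k$. Then $\cp(F,B)\geq k/50$.
\end{lemm}
\begin{proof}
Write $w=w(F,B)$ and suppose that $\E[w]<k/50$. Equip excursions with their holding times. Under $\E\bn$, an excursion whose first step goes to $x$ continues with law $\E[\psi_xP_x[\,\cdot\,]]$. Suppose that at time $t$ it is at $y$ and has local times $\ell$. The conditional law of $\beta$ is then proportional to $\psi_ye^{-\langle\ell,\beta\rangle}\P$.

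Put $\theta=\sqrt{1+2\ell}$, and let $\chi_t$ be $\cp(F,B)$ for the weights $W^\theta$. The process $\chi_t$ is continuous and nondecreasing. In~\eqref{eq:onesite}, the conditional covariance of $w$ and $\psi_x$ is $ab/(a+b)^2$. Hence the martingale $\E[w\mid\text{trajectory up to time }t]$ lies in $[\chi_t,\chi_t+\frac14]$. From any stopping time, the expected future increase of $\chi$ is therefore at most $1/4$. It follows that $\chi$ increases by $n$ with probability at most $4^{-n}$, for each integer $n$. The excursions from $F$ have total mass at most $2dW|F|$. So those with $\chi_\infty>k/25$ have mass at most $1$.

Consider the excursions that end in $F$, with $\cp(R,B)\geq k$ and $\chi_\infty\leq k/25$. They have mass at least $49k/50-1$. Condition on one of them. Then $\bn$ is distributed as in the model with weights $W^\theta\geq W$. By Markov's inequality, $w\leq k/4$ with probability at least $21/25$.

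Let $X=\bn[\text{start in $B$, hit }R\cup F]$. Its mean is at least $k$, by~\eqref{eq:hit} and Lemma~\ref{lem:rayleigh}. Given $\beta$ off $R$, the variable $X$ is a constant plus $\langle b,\psi\rangle$, where $b\leq\widehat\eta$ is the vector of effective weights from $B$ to $R\setminus F$. Its conditional mean is $w(R\cup F,B)$. Its conditional variance is $\E\langle b,Gb\rangle\leq\E\langle b,\psi\rangle\leq w(R\cup F,B)$. With Lemma~\ref{lem:gamma} this gives $\Var X\leq2\E[X]$, so $X>k/2$ with probability at least $1-8/k$.

By the Markov property, $w\geq X\min_R\Phi$. Thus, with conditional probability at least $3/4$, our excursion visits $\{\Phi<1/2\}$. But an excursion from $F$ that visits this set ends in $B$ with probability at least $1/2$. Such excursions therefore have mass at most $2\E[w]<k/25$, a contradiction.
\end{proof}

\subsection{Flow lines}
Let $\partial=A\cup B$. Start a path on an edge leaving $A$, with mass equal to the current through that edge. At each vertex, choose the next edge in proportion to the outgoing currents. This defines a measure $\fl$ on self-avoiding paths from $A$ to $B$, which we call \emph{flow lines}. Its total mass is $w(A,B)$, and the lines that use an edge $e$ have mass $|j_e|$.

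\begin{lemm}\label{lem:flow}
On $\Z^d$, if $A$ and $B$ are not adjacent, then
\begin{equation}\label{eq:length}
\E\sum_e|j_e|\leq C\sqrt{|V|\cp(A,B)}.
\end{equation}
Moreover, for every $\beta$, every $S\subset V$ and every $L\geq2$,
\begin{equation}\label{eq:flowhit}
\fl[\text{hit }S]\leq C(\log L)\,\bn[A\to B,\ \text{hit }S]+2L^{-d}m(S).
\end{equation}
\end{lemm}
\begin{proof}
Let $x\in V$. In the notation of~\eqref{eq:onesite}, $\Phi_x=a/(a+b)$ does not depend on $\beta_x$. The function $h=\psi\cdot(\Phi_x-\Phi)$ vanishes at $x$ and solves $\beta h=Wh$ on $V\setminus\{x\}$, so it does not depend on $\beta_x$ either. Thus $X_{xy}=j_{xy}/\psi_x=Wh_y$ satisfies $\E|j_{xy}|=\E|X_{xy}|$. Also $X_{xy}^2\leq\beta_x\,j_{xy}^2/c_{xy}$. Now~\eqref{eq:length} follows from the Cauchy--Schwarz inequality.

Suppose that $\Phi\leq2t$ on a set $S'$. The flow lines that hit $S'$, followed from their first visit to it, form a flow of strength $\fl[\text{hit }S']$. This flow is dominated by $j$, so its energy is at most $2t\,\fl[\text{hit }S']$. Thomson's principle gives $\fl[\text{hit }S']\leq2t\,m(S')$.

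If moreover $\Phi>t$ on $S'$ and $t\leq1/4$, then an excursion hitting $S'$ starts in $A$ and ends in $B$ with probability at least $t/2$. Hence $\fl[\text{hit }S']\leq4\,\bn[A\to B,\text{ hit }S']$. Apply this to the dyadic level sets of $\Phi$ in $S\cap\{L^{-d}<\Phi\leq1/2\}$, and apply the previous bound to $S\cap\{\Phi\leq L^{-d}\}$. Exchanging $A$ and $B$ handles $\Phi>1/2$.
\end{proof}

\section{Crossing excursions are wide}\label{sec:wide}
Fix $\alpha=1/200$ and $\varepsilon=\alpha/(10d)$. Let $\mathbb G$ be the group of signed permutations of the coordinates. A \emph{test law at scale $L$} is a $\mathbb G$-invariant probability measure $\mu$ on lattice paths $\gamma$ that start at $0$, stay in $\Lambda_L$, end on $\{|x|=L\}$, and have length at most $L^{1+\varepsilon}$. We identify paths with their ranges. A finite set $F$ is \emph{$\mu$-wide} if
\[
\mu\big[\,|F-\gamma|\geq L^{2+\alpha}\big]\geq(\log L)^{-2},
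\]
and \emph{thin} otherwise. This property is invariant under translations of $F$.

We also fix a large integer $K=K(d)$. It is large enough for Step~2 below and satisfies $K^{\alpha/2}\geq50$.

\subsection{One scale}

\begin{prop}\label{prop:wide}
Let $L$ be large and let $\mu$ be a test law at scale $L$. Let $A\subset\Lambda_{3L}$, $B=\Lambda_{KL}^c$ and $\partial=A\cup B$. If $N:=\cp(A,B)\geq L^{d-2-2\varepsilon}$, then
\[
\E\,\bn[A\to B,\ \text{the range is $\mu$-wide}]\geq N(\log L)^{-2}.
\]
\end{prop}
\begin{proof}
Suppose not. We show that lowering $W$ by a fraction $L^{-0.96}$ would lower the capacity by more than $N$.

\medskip
\emph{Step 1: thin excursions are insensitive to $W$.}
If $R$ is thin, then $\gamma\sim\mu$ satisfies, with probability at least $1-C(\log L)^{-2}$,
\begin{equation}\label{eq:thin}
|R-g\gamma|\leq L^{2+\alpha}\qquad\text{for all }g\in\mathbb G.
\end{equation}
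Take one such $\gamma$ and put $\Gamma=\bigcup_gg\gamma$, so that $|R+\Gamma|\leq CL^{2+\alpha}$. Adding a point of $\Gamma$ to a suitable reflection of itself shows that $2\Gamma$ contains $2ne_i$ for all $0\leq n\leq L$ and all $i$. Hence $|2d\,\Gamma|\geq L^d$. Theorem~\ref{th:plun} gives $|R|^{2d-1}\leq CL^{d(3+2\alpha)}$. Since $d\geq3$, every thin set has $|R|\leq L^{1.81}$.

Let $Z(W')$ be the expected total weight, at parameter $W'$, of the thin excursions from $A$ to $B$. Let $0\leq\delta\leq L^{-0.96}$ and $p=L^{0.05}$. For each such excursion, with range $R$, H\"older's inequality gives
\[
\E[\wt]\leq\E\big[\wt\,e^{\delta T_{R^+}}\big]^{1-1/p}\,\E\big[\wt\,e^{-(p-1)\delta T_{R^+}}\big]^{1/p}.
\]
Insert~\eqref{eq:changeW} and~\eqref{eq:subgauss}, and sum over the excursions using H\"older's inequality again:
\[
Z(W)\leq e^{C\delta+Cp\delta^2L^{1.81}}\,Z\big((1-\delta)W\big)^{1-1/p}\,Z\big((1+(p-1)\delta)W\big)^{1/p}.
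\]
We have $Z(W)\geq1$, and $Z\leq CL^{d-2}$ at all three parameters by~\eqref{eq:ohm}. Hence $Z((1-\delta)W)\geq(1-L^{-0.04})Z(W)$. The total capacity at $W'=(1-\delta)W$ is at most $N$ by Lemma~\ref{lem:rayleigh}. Therefore, at every such $W'$,
\begin{equation}\label{eq:persist}
\cp(A,B)\geq(1-o(1))N,\qquad\E\,\bn[A\to B,\ \text{wide}]\leq2N(\log L)^{-2}.
\end{equation}
From now on we work at such a parameter $W'$.

\medskip
\emph{Step 2: a random cut that meets thin sets in few points.}
Sample $\gamma\sim\mu$, with length $\ell$ and endpoint $v$, and an independent uniform point $s\in\Lambda_L$. Each vector $2Le_i$ is the difference of two images of $v$ under $\mathbb G$. By multilinearity, there are $g_1,\dots,g_d\in\mathbb G$ with $|\det(g_1v,\dots,g_dv)|\geq L^d$. Extend $g_i\gamma$ by concatenating translates of itself to a piecewise linear curve $\gamma_i:\mathbb R\to\mathbb R^d$, and put
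\[
\Theta(n)=s+\gamma_1(n_1)+\dots+\gamma_d(n_d),\qquad n\in\mathbb R^d.
\]
This map stays within distance $CL$ of the linear map $n\mapsto\sum_in_ig_iv/\ell$, whose value has norm between $cL|n|/\ell$ and $CL|n|/\ell$.

Let $Q$ be the boundary of the cube $[-b\ell,b\ell]^d$, where $b=b(d)$ is a large integer. Then $\Theta|_Q$ has winding number $\pm1$ around each point of $\Lambda_{3L}$. If $K$ is large, it has winding number $0$ around each point of $B$. Consequently every lattice path from $A$ to $B$ meets
\[
\Sigma=\Theta(Q\cap\Z^d)+\Lambda_d,
\]
and we may assume that $\Sigma\subset\Lambda_{(K-1)L}\setminus\Lambda_{4L}$. Below, $\P$ and $\E$ include the average over $(\gamma,s)$. Counting the values of $s$, and using~\eqref{eq:ohm}, we get
\begin{equation}\label{eq:cut}
\P[x\in\Sigma]\leq C\ell^{d-1}L^{-d}\leq CL^{-1+d\varepsilon},\qquad\E[m(\Sigma)]\leq CL^{d-2},
\end{equation}
where the first bound holds conditionally on $\gamma$.

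We claim that every thin set $R$ satisfies
\begin{equation}\label{eq:few}
\P\big[|R\cap\Sigma|>L^{3\alpha}\big]\leq C(\log L)^{-2}.
\end{equation}
Fix $\gamma$ satisfying~\eqref{eq:thin} and a face of $Q$. Let $\mathcal T$ be the set of integer points $n$ of this face with $\Theta(n)\in R+\Lambda_d$. Since $d\geq3$, the face has two free coordinates $i\neq i'$. Let $\pi_i$ be the projection that forgets the coordinate $i$. Then $|\mathcal T|\leq|\pi_i\mathcal T|\,|\pi_{i'}\mathcal T|$. A given point lies in $\pi_i\mathcal T$ for at most $C|R-g_i\gamma|$ values of $s$. So the mean of $|\pi_i\mathcal T|$ is at most
\[
C\ell^{d-2}L^{2+\alpha}L^{-d}\leq CL^{1.1\alpha},
\]
and likewise for $i'$. Hence $|\mathcal T|\leq L^{2.8\alpha}$ except with probability $CL^{-0.3\alpha}$. Summing over the faces proves~\eqref{eq:few}.

\medskip
\emph{Step 3: the current is sensitive to $W$.}
Given $\beta$ and $\Sigma$, let $\Sigma_0$ be the set of $x\in\Sigma$ such that
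\[
P_x\big[\text{the walk visits at most $L^{3\alpha}$ points of $\Sigma$}\big]\geq L^{-\alpha},
\]
and let $S=\Sigma\setminus\Sigma_0$. By the Markov property at the first visit to $S$,
\[
\bn[A\to B,\text{ hit }S]\leq\bn\big[A\to B,\ |\text{range}\cap\Sigma|>L^{3\alpha}\big]+L^{-\alpha}m(\Sigma).
\]
By~\eqref{eq:persist}, \eqref{eq:cut} and~\eqref{eq:few}, the right-hand side has mean at most $CN(\log L)^{-2}$. So~\eqref{eq:flowhit} gives $\E\,\fl[\text{hit }S]=o(N)$. Every flow line meets $\Sigma$, and therefore
\begin{equation}\label{eq:flux}
\E\sum_{x\in\Sigma_0}\sum_{y\sim x}|j_{xy}|\geq N/2.
\end{equation}

Call a point $x\in\Sigma$ \emph{late} for an excursion if the excursion visits $x$ and, from its first visit to $x$ on, visits at most $L^{3\alpha}$ points of $\Sigma$. An excursion has at most $L^{3\alpha}$ late points, because the first of them is followed by all the others. For $x\in\Sigma_0$ we have $\bn[x\text{ is late}]\geq L^{-\alpha}m(\{x\})$. Thus
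\[
\sum_{x\in\Sigma_0}m(\{x\})\leq L^{4\alpha}m(\Sigma).
\]
Combining this with~\eqref{eq:flux} and~\eqref{eq:cut} through the Cauchy--Schwarz inequality, we find
\[
\E\sum_{x\in\Sigma}\sum_{y\sim x}\frac{j_{xy}^2}{m(\{x\})}\geq\frac{cN^2}{L^{d-2+4\alpha}}\geq cNL^{-4\alpha-2\varepsilon}.
\]
The cut $\Sigma$ is independent of $\beta$. By Lemma~\ref{lem:rayleigh} and the first bound in~\eqref{eq:cut},
\[
\frac{d}{dW'}\cp(A,B)\geq cNL^{1-4\alpha-(d+2)\varepsilon}\geq NL^{0.975}.
\]
This holds on an interval of length $WL^{-0.96}$ on which $0\leq\cp(A,B)\leq N$. That is impossible for large $L$.
\end{proof}

\subsection{Many scales}

\begin{prop}\label{prop:chain}
Let $r$ be large and $\rho\geq r$. Suppose that $\cp(\Lambda_L,\Lambda_{KL}^c)\geq L^{d-2-\varepsilon}$ for all $r\leq L\leq\rho^2$. Then $\cp(\Lambda_r,\Lambda_\rho^c)\geq r^{\alpha/4}$.
\end{prop}
\begin{proof}
Put $L_k=K^{2k}r$, and let $n\geq0$ be minimal with $L_{n+1}\geq\rho$.

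$\bullet$ \emph{Test laws.} Let $k\leq n+1$, $L=L_{k+1}$, $B=\Lambda_{KL}^c$ and $N=\cp(\Lambda_L,B)$. Consider the flow lines from $\Lambda_L$ to $B$ under $\E\fl$, a measure of mass $N$. By~\eqref{eq:length}, their average length is at most $CL^{1+\varepsilon/2}$. So the lines of length at most $L_k^{1+\varepsilon}$ have mass at least $N/2$. From each such line, keep the part that starts at its first point of norm $2L$ and stops when it has moved a distance $L_k$. Translate this part to start at the origin. After normalization, we get a test law $\mu_k$ at scale $L_k$.

$\bullet$ \emph{A wide set emits many wide paths.} Let $k\leq n$, and let $F\subset\Lambda_{2KL_k}$ be $\mu_k$-wide. Keep the notation $L,B,N$. Select each point $v$ with $3L/2\leq|v|\leq5L/2$ independently with probability $L_k^{-2-\alpha}$. Let $A\subset\Lambda_{3L}\setminus\Lambda_L$ be the union of the selected translates $F+v$.

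A path $x+\gamma$ meets $F+v$ for exactly $|F-\gamma|$ values of $v$. Hence the flow lines that hit $A$ have expected mass at least $cN(\log L)^{-2}$. By~\eqref{eq:flowhit}, time reversal and~\eqref{eq:hit}, the average of $\cp(A,B)$ over the selection is at least $cN(\log L)^{-3}$. This capacity never exceeds $CL^{d-2}$, and the number of selected points is binomial. So some realization has at most $CL^{d-2-\alpha}$ translates and $\cp(A,B)\geq cN(\log L)^{-3}$.

Apply Proposition~\ref{prop:wide} to this set $A$ and to $\mu_{k+1}$. By the pigeonhole principle, for some $v$, the $\mu_{k+1}$-wide excursions from $A$ to $B$ that start in $F+v$ have expected weight at least $L^{\alpha/2}$. Translate them by $-v$. We obtain $\mu_{k+1}$-wide paths in $\Lambda_{2KL}$, of expected total weight at least $L^{\alpha/2}$. They start in $F$, never return to $F$, and stop on entering $B-v\subset\Lambda_L^c$.

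$\bullet$ \emph{Gluing.} Let $B_*=\Lambda_{L_{n+1}}^c$. We show by downward induction on $k\leq n$ that every $\mu_k$-wide set $F\subset\Lambda_{2KL_k}$ has $\cp(F,B_*)\geq L_k^{\alpha/4}$.

For $k=n$ we have $\cp(F,B_*)\geq\cp(F,B-v)\geq L^{\alpha/2}$. For $k<n$, take $\partial=F\cup B_*$. By~\eqref{eq:prefix}, the excursions that begin with one of the paths above have mass at least $L_{k+1}^{\alpha/2}$. By induction, their ranges have capacity at least $L_{k+1}^{\alpha/4}\geq50L_k^{\alpha/4}$. Lemma~\ref{lem:glue} completes the induction.

Finally, $\Lambda_r$ is $\mu_0$-wide, because $|\Lambda_r|\geq r^3$.
\end{proof}

\section{A finite-size criterion for transience}\label{sec:criterion}
In this section $r$ is large. We tile $\Z^d$ by translates of $\Lambda_r$. For finite $D\subset\Z^d$, let $G_D$ be the Green function with $V=D$.

We will cut paths in the following way. Let $S,S'\subset D$ be disjoint, with $x\in S$ and $y\in S'$. Let $w_D(a,b)$ be the total weight of the paths from $a$ to $b$ with interior in $D\setminus(S\cup S')$. Decomposing a path at its first visit to $S'$ and at the preceding visit to $S$ gives
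\begin{equation}\label{eq:cutting}
G_D(x,y)\leq\sum_{a\in S,\,b\in S'}G_D(x,a)\,w_D(a,b)\,G_D(b,y).
\end{equation}

Call an event \emph{likely} if it has probability at least $r^{-C}$. Call a variable $X$ likely if $\{X\geq r^{-C}\}$ is. Let $D$ be a translate of $\Lambda_{10r}$. With probability at least $1-Cr^{d-C'/2}$, all values of $\beta$ and $G_D$ on $D$ are at most $r^{C'}$. So a likely event remains likely after imposing these bounds, provided $C'$ is large enough. In particular, if $G_D(x,y)$ is likely, then so is $\max_{a,b}w_D(a,b)$, uniformly in $S$ and $S'$. This maximum depends only on $\beta$ in $D\setminus(S\cup S')$.

\begin{lemm}[Local connections]\label{lem:local}
Suppose that $\cp(\{0\},\Lambda_r^c)\geq r^{-2d}$. Then $G_{\Lambda_{10r}}(0,v)$ is likely, uniformly in $v\in\Lambda_{5r}$.
\end{lemm}
\begin{proof}
Write $G=G_{\Lambda_{10r}}$. Let $w_{xy}$ be the total weight of the paths from $x$ to $y$ in $\Lambda_{10r}$ whose interior avoids $x$ and $y$. With $x$ and $y$ wired, $w_{xy}\leq W\sum_{z\sim x}\psi_z$ and $\E[\psi_z^2]\leq1+1/W$. Hence $\E[w_{xy}^2]\leq C$. Moreover,
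\[
w_{xy}/(\beta_x\beta_y)\leq G(x,y)\leq G(x,x)\,w_{xy}\,G(y,y).
\]
By the Paley--Zygmund inequality, $G(x,y)$ is likely if and only if $\E[w_{xy}]\geq r^{-C}$.

We claim that if $G(x,y)$ and $G(y,z)$ are likely, then so is $G(x,z)$. Let $\omega$ be a path counted in $w_{xy}$, with range $R$. Let $E_\omega$ be the event that $z\in R^+$, or that the paths from some $a\in R^+$ to $z$ with interior in $\Lambda_{10r}\setminus(R^+\cup\{z\})$ have total weight at least $r^{-C}$. This event is likely by~\eqref{eq:cutting}, and it is independent of $\wt(\omega)$. So $X=\sum_\omega\wt(\omega)\mathbf 1_{E_\omega}$ has mean at least $r^{-C}$. Since $X\leq w_{xy}$, it is likely.

Now impose polynomial bounds on $\beta$ and $G$. On $E_\omega$, some point $a\in R$ has $G(a,z)\geq r^{-C}$. The paths $\omega$ through a given point $a$ have total weight at most $r^CG(x,a)$. So if $X\geq r^{-C}$, some point $a$ has both $G(x,a)\geq r^{-C}$ and $G(a,z)\geq r^{-C}$. The claim follows from $G(x,z)\geq G(x,a)G(a,z)/G(a,a)$.

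Let $1\leq n\leq r$. By the hypothesis and symmetry, there is $x\in\Lambda_n$ with $x_1=n$ such that $G_{\Lambda_n}(0,x)$ is likely. Reflect in the plane $\{x_1=n\}$ and apply the claim: $G(0,2ne_1)$ is likely. The same holds for the other coordinate directions and for starting points in $\Lambda_{5r}$. Any $v\in\Lambda_{5r}$ can be reached from $0$ by a bounded number of such steps and unit steps.
\end{proof}

\begin{lemm}[An isocapacitary inequality]\label{lem:iso}
There is an integer $C_0\geq1$ with the following property. Suppose that $\cp(\{0\},\Lambda_r^c)\geq r^{-2d}$. Let $U\subset\Lambda_L$ with $\log L\leq(\log r)^2$, and suppose that every tile $Q\subset U$ has $\cp(Q,U^c)\geq r^{\alpha/8}$. Then
\[
\cp(F,U^c)\geq r^{-C_0}|F|^{1/5}\qquad\text{for all $F\subset U$ with $|F|\geq r^{C_0}$.}
\]
\end{lemm}
\begin{proof}
Take $\partial=F\cup U^c$. Let $R$ be the union of $\partial$ and of the ranges of the excursions in $\mathcal C_2$. By Lemma~\ref{lem:gamma}, $R$ meets every tile with probability $1-o(1)$. Condition on a configuration with this property. By~\eqref{eq:posterior} and restriction, $\beta$ outside $R^+$ still has its original law.

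\emph{Link} two points $x,y\in R^+$ if the paths from $x$ to $y$ in $x+\Lambda_{30r}$, with interior outside $R^+$, have total weight at least $r^{-C}$. Here $C$ is a large constant, and links are unoriented. Neighbors in $R^+$ are always linked.

$\bullet$ \emph{Isoperimetry of the links.} Consider sets $S$ with $F\subset S\subset R^+\cap U$, and let $n(S)$ be the number of tiles that meet $S$. We claim that, with probability $1-o(1)$, every such $S$ with $n(S)\geq r^C$ has at least $n(S)^{3/5}$ links to $R^+\setminus S$.

Fix $S$ with $n(S)=n$. There are at least $n^{2/3}$ pairs of adjacent tiles of which exactly one meets $S$. Each pair contains points $x\in S$ and $y\in R^+\setminus S$ with $|x-y|\leq5r$. By Lemma~\ref{lem:local} and~\eqref{eq:cutting}, a link between $S$ and $R^+\setminus S$ is realized inside $x+\Lambda_{10r}$ with probability at least $r^{-C}$. These events are independent for $cn^{2/3}$ of the pairs. So $S$ violates the claim with probability at most $\exp(-n^{2/3}r^{-C})$.

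Every point of $R^+$ is connected to $\partial$ inside $R^+$. Hence $S$ is determined by the lattice edges between $S$ and $R^+\setminus S$. If $S$ violates the claim, there are fewer than $n^{3/5}$ such edges. This leaves at most $(CL^d)^{n^{3/5}}$ candidates, and a union bound proves the claim.

$\bullet$ \emph{A lower bound on the energy.} Let $\mathcal E=\sum_{\text{links}}(\Phi_x-\Phi_y)^2$. Put $M=\lceil\log r\rceil$ and $\Delta=1/(M+1)$. For $1\leq i\leq M$, let $n_i=n(R^+\cap\{\Phi>i\Delta\})$. At most $r^Cn_i$ links touch this level set. If $n_{i+1}\geq r^C$, then the claim, the coarea formula and the Cauchy--Schwarz inequality give
\[
\Delta\,n_{i+1}^{3/5}\leq(r^Cn_i\mathcal E)^{1/2}.
\]
In all cases, $n_{i+1}\leq\big(r^C(1+\mathcal E)n_i\big)^{5/6}$. Since $n_1\leq CL^d$, iteration gives $n_M\leq r^C(1+\mathcal E)^5$. But $n_M\geq|F|/|\Lambda_r|$. Hence $1+\mathcal E\geq r^{-C}|F|^{1/5}$ with probability $1-o(1)$.

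$\bullet$ \emph{An upper bound on the energy.} Let $\mathcal B$ be the event that $\psi_y\leq r\psi_x$ for all neighbors $x,y$. It has probability $1-o(1)$. Indeed, $\psi_y/\psi_x\leq\beta_x/W$ if $x\in V$. If $x\in\partial$ and $y\in V$, then $w_y\geq W$, so $\psi_y$ has an exponential tail.

On $\mathcal B$ we have $\beta\leq Cr$, so linked points satisfy $\psi_y\geq r^{-C}\psi_x$. Their effective conductance inside $x+\Lambda_{30r}$ is at least $r^{-C}\psi_x\psi_y$. Therefore
\[
(\Phi_x-\Phi_y)^2\leq r^C\psi_x^{-2}\sum_{e\subset x+\Lambda_{30r}}j_e^2/c_e.
\]
On $\mathcal B$ we also have $\P[x\in R^+\mid\beta]\leq r^C\psi_x^2$, since $m(\{z\})\leq\sum_{z'}c_{zz'}$ for $z\in V$. Summing over $x$ gives $\E[\mathcal E;\mathcal B]\leq r^C\cp(F,U^c)$. Comparing the two bounds proves the lemma.
\end{proof}

\begin{prop}[Finite-size criterion]\label{prop:criterion}
Let $C_1=11C_0$. If $\cp(\Lambda_r,\Lambda_{r^{C_1}}^c)\geq r^{\alpha/4}$ for one large $r$, then the VRJP is transient.
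\end{prop}
\begin{proof}
Put $r_0=r$ and $r_{k+1}=r_k^{C_1}$. By subadditivity, $\cp(\{0\},\Lambda_r^c)\geq r^{-2d}$.

Grow a set $U$ from $\{0\}$ to $\Lambda_{r_2}$ by adding one vertex at a time, in order of increasing norm. We show that, at every step, all tiles $Q\subset U$ satisfy $\cp(Q,U^c)\geq r^{\alpha/4}/50$. Adding a vertex $y$ lowers this capacity by at most $2dW$, which bounds the expected weight of the excursions ending at $y$. A tile that has just become a subset of $U$ has a whole face adjacent to $U^c$, so its capacity is at least $Wr^{d-1}$. Thus Lemma~\ref{lem:iso} applies to the new set $U$, and gives
\begin{equation}\label{eq:large}
\cp(F,U^c)\geq r_1^{1/10}\qquad\text{for all $F\subset U$ with $|F|\geq r_1/2$.}
\end{equation}
Let $Q=z+\Lambda_r\subset U$ be a tile. By hypothesis, the excursions from $Q$ that reach $U^c$ or leave $z+\Lambda_{r_1}$ have mass at least $r^{\alpha/4}$. Their ranges meet $U^c$ or satisfy~\eqref{eq:large}. Lemma~\ref{lem:glue} then restores the bound $r^{\alpha/4}/50$.

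So~\eqref{eq:large} holds for $U=\Lambda_{r_2}$. Taking $F=\Lambda_{r_1}$ gives the hypothesis of the proposition with $r_1$ in place of $r$. By iteration, for all $k\geq1$,
\[
\cp(F,\Lambda_{r_{k+1}}^c)\geq r_k^{1/10}\qquad\text{for all }F\in\mathcal F_k:=\{F\subset\Lambda_{r_k+1}:|F|\geq r_k/2\}.
\]
A path from $F\in\mathcal F_k$, stopped on leaving $\Lambda_{r_{k+1}}$, has its range in $\mathcal F_{k+1}$. Lemma~\ref{lem:glue} and downward induction on $k$ give $\cp(F,\Lambda_{r_{n+1}}^c)\geq r_k^{1/10}/50$ for all $F\in\mathcal F_k$ and $n\geq k$.

Taking $k=1$ and using subadditivity, we get $\inf_n\cp(\{0\},\Lambda_n^c)>0$. By Lemma~\ref{lem:gamma}, $w(\{0\},\Lambda_n^c)$ does not tend to $0$ in probability. By the one-vertex property, neither does $\psi_0$. Theorem~\ref{th:vrjp} gives transience.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:cond}]
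Let $\kappa=\varepsilon/(4C_1)$. By Lemma~\ref{lem:rayleigh}, it suffices to show that $L^{2-d}N_{W_c}(L)\leq L^{-\kappa}$ for large $L$. Suppose that this fails. By continuity, $L^{2-d}N_W(L)>L^{-\kappa}$ for some $W<W_c$ close to $W_c$.

Put $r=\lfloor L^{1/(3C_1)}\rfloor$ and $\rho=r^{C_1}$. By~\eqref{eq:scales}, for all $r\leq\ell\leq\rho^2$,
\[
\cp(\Lambda_\ell,\Lambda_{K\ell}^c)\geq c\,\ell^{d-2}L^{-\kappa}\geq\ell^{d-2-\varepsilon}.
\]
Propositions~\ref{prop:chain} and~\ref{prop:criterion} show that the VRJP is transient at $W$. This contradicts $W<W_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:walk}]
Add a vertex $\dagger$, joined to each point of $\Lambda_L$ by an edge of weight $1/t$. Let $B=\Lambda_{2L}^c$ and $\partial=B\cup\{\dagger\}$. Until it hits $\partial$, the VRJP on this graph is the VRJP on $\Z^d$, killed at rate $1/t$ while it is in $\Lambda_L$. By Theorem~\ref{th:vrjp},
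\[
\E\,\bn[\dagger\to B]=\frac1t\sum_{x\in\Lambda_L}\E\big[\psi_xP_x[\text{hit $B$ before $\dagger$}]\big]\geq\frac{|\Lambda_L|}{et}\,\P\Big[\max_{s\leq t}|Y_s|>3L\Big].
\]
Each of these excursions, reversed, starts in $B$ and hits $\Lambda_L$. By~\eqref{eq:prefix} and restriction, the left-hand side is at most $N_W(L)$. Hence, for every $W>0$,
\begin{equation}\label{eq:exit}
\P\Big[\max_{s\leq t}|Y_s|>3L\Big]\leq\frac{e\,t\,N_W(L)}{|\Lambda_L|}.
\end{equation}
Theorem~\ref{th:cond} now gives the tail bound for distances larger than $3$. For smaller distances, use that the first jump occurs at rate $2dW$. Integrating the tail bound gives the second moment.
\end{proof}

\section{Some consequences of our results}\label{sec:cons}

\subsection{The critical two-point function}
Consider
\[
\tau_h(x)=\int_0^\infty e^{-ht}\,\P[Y_t=x]\,dt.
\]
By the BFS--Dynkin isomorphism~\cite{BHS19,CHLZ25}, this is the infinite-volume two-point function of the $\mathrm{H}^{2|2}$-model with uniform pinning $h$. In a diffusive phase, the diffusion constant $D(h)=h^2\sum_x|x|^2\tau_h(x)$ stays bounded away from zero as $h\downarrow0$. Integrating the second moment bound of Theorem~\ref{th:walk} in time gives the following.

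\begin{coro}
For $W\leq W_c$ and $h>0$, we have $D(h)\leq Ch^{\kappa/(2+\kappa)}$.
\end{coro}

\subsection{Approaching the critical point}
Define the conductivity by $\sigma(W)=\limsup_{L\to\infty}L^{2-d}N_W(L)$. By~\eqref{eq:exit}, it controls the displacement on the diffusive scale:
\[
\limsup_{t\to\infty}\P\Big[\max_{s\leq t}|Y_s|\geq a\sqrt t\Big]\leq C\sigma(W)/a^2\qquad\text{for all }a>0.
\]

\begin{coro}
For $W>W_c$ close to $W_c$, we have $\sigma(W)\leq C(W-W_c)^{2\kappa/d}$.
\end{coro}
\begin{proof}
Write $W=(1+s)W_c$, $\ell=\lfloor s^{-2/d}\rfloor$ and $w=w(\Lambda_\ell,\Lambda_{2\ell}^c)$. Apply~\eqref{eq:changeW} with $S=\Lambda_{2\ell+2}$, followed by the Cauchy--Schwarz inequality and~\eqref{eq:subgauss}. With Lemma~\ref{lem:gamma} and Theorem~\ref{th:cond}, this gives
\[
N_W(\ell)\leq2e^{Cs^2\ell^d}\,\E_{W_c}[w^2]^{1/2}\leq C\big(N_{W_c}(\ell)+1\big)\leq C\ell^{d-2-\kappa}.
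\]
By~\eqref{eq:scales}, $\sigma(W)\leq C\ell^{-\kappa}$.
\end{proof}

\end{document}
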